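# Degree bounds for invariants of reductive groups from their diagonalizable subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the degrees of separating and generating invariants of a complex reductive group polynomially in the corresponding degree for a maximal torus, or for the Cartan subgroups if the group is disconnected. The degree of the group, which governs the previous general bounds, enters only logarithmically. It follows that invariants of tuples of $n\times n\times n$ tensors are generated in degree $2^{O(n)}$, matching the known exponential lower bound. It also follows that the separating Noether number of a finite group $G$ is polynomially equivalent to the product of $\log|G|$ and the largest element order.

## 1. Introduction

Let $G$ be a complex reductive group, possibly disconnected, of dimension $g$ and rank $r$. Let $V$ be a finite-dimensional representation. Write
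$$\sigma(G,V)\le\beta_{\rm sep}(G,V)\le\beta(G,V)$$
for the least positive integers $d$ such that the homogeneous invariants of degrees $1,\dots,d$ respectively cut out the null cone, separate the closed orbits, and generate $\mathbb C[V]^G$. Let $\Delta$ be the degree of the closure of the image of $G$ in $\operatorname{End}V$, summed over its components.

### Previous results

For diagonalizable groups these numbers are determined by the monoid of invariant monomials. See Wehlau [Weh] for generators, Domokos [Dom] for separating sets, and Huang [Hu] for finite abelian groups.

For general groups the best bounds are Derksen's [Der], which improved those of Popov. Derksen proved
$$\beta(G,V)\le\max\{2,\tfrac38\dim V\cdot\sigma(G,V)^2\}\tag{1}$$
and bounded $\sigma$ by a Bézout estimate for $\Delta$. That estimate is exponential in $\dim G$. For $\mathrm{SL}_n^3$ acting on tuples of tensors it is $2^{O(n^2)}$ [BGOWW]. Derksen and Makam [DM2] obtained the lower bound $2^{\Omega(n)}$ by transferring lower bounds from tori.

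For finite groups, let $\beta(G)$ and $\beta_{\rm sep}(G)$ be the suprema over $V$. Noether proved $\beta(G)\le|G|$. Hegedűs, Maróti and Pyber [HMP] proved $\beta(G)\le|G|^{39/40}$ for simple groups of Lie type, and left open whether alternating groups admit any such power saving.

### New results

We show that upper bounds also transfer from diagonalizable subgroups.

Fix a maximal compact subgroup $K\subset G$. A *Cartan subgroup* of $K$ is a closed, topologically cyclic subgroup of finite index in its normalizer. Every element of $K$ lies in one, and they form finitely many conjugacy classes [BtD, IV.4]. Put
$$D=\max_H\sigma(H,V),\qquad D_0=\sigma(T,V)\le D,$$
where $H$ runs over the complexified Cartan subgroups and $T$ is a complexified maximal torus of $K$.

If $G$ is connected, then $D=D_0$. If $G$ is finite, then $D_0=1$ and $D$ is the largest order of an eigenvalue of an element of $G$. Set
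$$\Lambda=(g+1)\log\bigl(2(g+1)D\Delta\bigr).$$

**Theorem 1.** *There is an absolute constant $C$ such that, for all $G$ and $V\neq0$,*
$$\sigma(G,V)\le C\Lambda^4D^6D_0,\qquad \beta_{\rm sep}(G,V)\le C\Lambda^5D^6D_0^2,$$
$$\beta(G,V)\le C\dim V\cdot\Lambda^8D^{12}D_0^2.$$
*Conversely, $\sigma(G,V^{\oplus k})\ge D$ for every $k\ge r+1$.*

The numbers $D,D_0,\Lambda$ are the same for $V$ and $V^{\oplus k}$. The theorem therefore determines all three degrees for $V^{\oplus k}$, $k>r$, up to a polynomial in $D$, $\Lambda$ and the dimension.

**Corollary 2.** *Let $n\ge2$.*

1. *For $\mathrm{SL}_n^3$ acting on $k$-tuples of $n\times n\times n$ tensors, $\beta\le2^{O(n)}$, uniformly in $k$.*
2. *For $\mathrm{SL}_n$ acting on $k$-tuples of forms of degree $d\ge3$, $\beta\le d^{O(n)}$, uniformly in $k$. If $k\ge n$, then $\sigma\ge(d-1)^{n-1}$.*
3. *If $G$ is connected and all weights of $V$ have norm at most $d\ge2$, then $\beta_{\rm sep}(G,V)\le C_G\,d^{8r}\log^5d$.*
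4. *The invariants of any finite subgroup of $\mathrm{GL}_n(\mathbb Q)$ are generated in degree $n^{O(1)}$.*

For $k\ge9$, part 1 is optimal up to the constant in the exponent, by [DM2]. Part 4 extends the polynomial bound for permutation groups due to Göbel [Göb]. Theorem 1 also gives a new proof that matrix semi-invariants are generated in polynomial degree [DM1], since there $D=n$ by Birkhoff's theorem.

**Corollary 3.** *There are absolute constants $c,C>0$ such that every finite group $G\neq1$, with largest element order $o(G)$, satisfies*
$$\bigl(o(G)\log|G|\bigr)^c\le\beta_{\rm sep}(G)\le C\,o(G)^6\log^5|G|.$$
*In particular, $\beta_{\rm sep}(S_n)=\exp\Theta(\sqrt{n\log n})$ and $\beta_{\rm sep}(\mathrm{GL}_n(\mathbb F_q))=q^{\Theta(n)}$ for $n\ge 2$.*

The exponents are not optimized. We do not remove the factor $\dim V$ from the bound on $\beta$. Thus the question of [HMP] on alternating groups is answered here for separating invariants only.

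### Method

In §2 we show that certain matrix coefficients lie in the convex hull of the roots of unity of order at most $D$. In §3 we deduce that every subvariety of the projective quotient has large Urysohn width, and hence large degree. In §4 we use this to construct a log canonical centre inside a prescribed fibre of the quotient map. In §5, vanishing theorems produce the invariants.

The exponential functional in §4 is an equivariant version of the one in OpenAI's proof of Fujita's freeness conjecture [OAI]. The strategy of shrinking the centre of a minimizer also appears there. Specializing from general points of a centre is due to Angehrn and Siu [AS]. Fujita's statement itself does not apply here, since our quotient is singular and its polarization is not Cartier. We use no theorem of [OAI].

**Notation.** Put $N=\dim V$, $S=\mathbb C[V]$, $R=S^G$ and $X=\operatorname{Spec}R$. Let $\Pi:V\to X$ be the quotient map. Fix a $K$-invariant Hermitian product $(\cdot,\cdot)$ on $V$, with moment map $\mu$. By Kempf–Ness theory, an orbit is closed exactly when it meets $\mu^{-1}(0)$, and $\mu^{-1}(0)/K\to X$ is a homeomorphism [Sch].

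Write $\langle w\rangle=(1+|w|^2)^{1/2}$. For a finite-dimensional space $U\subset S$, put $|U|^2=\sum|u_i|^2$ for some basis $(u_i)$. If $U$ is $G$-stable, we choose the basis so that $|U|$ is $K$-invariant. In pointwise estimates, $c$ denotes a positive constant independent of the point.

## 2. Diagonalizable subgroups

Let $H$ be a complexified Cartan subgroup. Choose an orthonormal weight basis $e_i$ of $V$, with characters $\chi_i$ and coordinates $x_i$. As in [Dom], let
$$\mathcal B=\{\alpha\in\mathbb N^N:\textstyle\prod\chi_i^{\alpha_i}=1\}.$$
This monoid spans the rational cone $\{p\ge0:\sum p_i\,d\chi_i=0\}$. A *circuit* is the smallest nonzero element of $\mathcal B$ on an extremal ray of this cone. We use three facts.

* The integer relations among the $\chi_i$ supported on the support of a circuit $\alpha$ form the group $\mathbb Z\alpha$. In particular, this support has at most $r+1$ elements.
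* The support of every nonzero element of $\mathcal B$ contains that of a circuit. Together with the first fact, this shows that $\sigma(H,V)$ is the largest degree $|\alpha|$ of a circuit, or $1$ if there is none.
* If $\mu(w)=0$, then $(|w_i|^2)_i$ lies in the cone, and so is a nonnegative combination of circuits.

**Lemma 2.1.** *If $k\ge r+1$, then $\sigma(G,V^{\oplus k})\ge D$.*

*Proof.* We may assume $D>1$. Choose $H$ and a circuit $\alpha$ with $|\alpha|=D$. Form $w\in V^{\oplus k}$ by placing the nonzero vectors $\sqrt{\alpha_i}\,e_i$ in different copies of $V$.

The element $\mu(w)=\sum\alpha_i\mu(e_i)$ is fixed by $H\cap K$ and vanishes on its Lie algebra. That Lie algebra is also the Lie algebra of the centralizer of $H\cap K$. Hence $\mu(w)=0$, and $w$ is not in the null cone.

On the support of $\alpha$, the group $H$ acts through the whole group $\{z:z^\alpha=1\}$, which contains the scalar $e^{2\pi i/D}$. So every homogeneous invariant that is nonzero at $w$ has degree divisible by $D$. ∎

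**Lemma 2.2.** *Let $\mu(w)=0$, $|w|=1$ and $\gamma\in K$. Then $(\gamma w,w)$ lies in the convex hull of the roots of unity of order at most $D$. Consequently, if $|z|=1$ and $|\gamma w-zw|\le\delta$, then $|z-\zeta|\le\delta$ for one of these roots $\zeta$.*

*Proof.* Choose $H\ni\gamma$. Then $(\gamma w,w)$ is a convex combination of the numbers $|\alpha|^{-1}\sum\alpha_i\chi_i(\gamma)$, with $\alpha$ a circuit. Each is an average of $q\le D$ unit complex numbers with product $1$. We show that such an average lies in the convex hull of the $q$th roots of unity.

This is clear for $q\le2$. For $q\ge3$, maximizing a real linear functional on these averages amounts to maximizing $\sum\cos\psi_j$ with $\sum\psi_j$ fixed modulo $2\pi$. By the formula for $\cos\psi_i+\cos\psi_j$, at a maximum every pair satisfies $\psi_i\equiv\psi_j$ or $\psi_i+\psi_j\equiv\pi$.

In the second case we can vary $\psi_i$ freely, keeping $\psi_i+\psi_j$ and the value fixed. The resulting maxima violate the alternative for $\psi_i$ and a third angle. Hence all angles are equal, and the maximum is attained at a $q$th root of unity.

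For the last assertion, $\operatorname{Re}\bar z(\gamma w,w)\ge1-\delta^2/2$. So $\operatorname{Re}\bar z\zeta\ge1-\delta^2/2$ for one of the roots $\zeta$. ∎

**Lemma 2.3.** *Let $Gv$ be closed, and let $U\subset S_{\le k}$ be a $G$-submodule with $|U|(v)\ne0$. Then $|U|(w)\ge c\langle w\rangle^{-k(D_0-1)}$ on $\Pi^{-1}(\Pi(v))$.*

*Proof.* We may assume $\mu(v)=0$. Use weight coordinates for $T$. For $v'\in Kv$, choose a weight vector $u\in U$ with $u(v')\ne0$, and a monomial of $u$ that is nonzero at $v'$.

By the third fact above, each variable in this monomial divides a circuit monomial that is nonzero at $v'$. Completing each factor in this way gives a monomial $x^{\alpha}$ of degree at most $k(D_0-1)$ such that $x^\alpha u$ is $T$-invariant and nonzero at $v'$.

By compactness, finitely many such $T$-invariants have maximum modulus at least $c$ on a $K$-stable neighbourhood $\Omega$ of $Kv$. The asserted bound follows on $T\Omega$. By $K$-invariance it holds on $KT\Omega$, which equals $G\Omega$ because $G=KTK$. Every orbit in the fibre has $v$ in its closure, so $G\Omega$ contains the fibre. ∎

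## 3. Subvarieties of the quotient have large degree

Fix a common multiple $Q$ of $1,\dots,D$ such that $\bigoplus_iR_{Qi}$ is generated by $R_Q$. For an irreducible subvariety $Y\subset\operatorname{Proj}R$ of dimension $l$, put $\deg Y=Q^{-l}(\mathcal O(Q)^l\cdot Y)$.

**Proposition 3.1.** *If $l\ge1$, then $\deg Y\ge(64\,lD^3)^{-2l}$.*

For a compact metric space $Y$, the Urysohn width $UW_{n-1}(Y)$ is the infimum of the largest fibre diameter over continuous maps to $(n-1)$-dimensional polyhedra. The Hausdorff content $HC_n(Y)$ is the infimum of $\sum r_i^n$ over covers by balls of radii $r_i$. We use Nabutovsky's inequality [Nab]
$$UW_{n-1}(Y)\le8n\,HC_n(Y)^{1/n}.\tag2$$
It sharpens work of Gromov, Guth, Liokumovich–Lishak–Nabutovsky–Rotman and Papasoglu.

*Proof.* Let $\Sigma=\{w:\mu(w)=0,\ |w|=1\}/K$, with the quotient of the Euclidean distance. The circle $\mathbb T=\mathbb R/\mathbb Z$ acts isometrically by scalars, and $\Sigma/\mathbb T=\operatorname{Proj}R$. Give $Y$ the resulting distance $d$.

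**Step 1: rounding.** Call $\theta\in\mathbb T$ a *$\delta$-return* if $d(\theta x,x)\le\delta$ for some $x\in\Sigma$. Suppose $\delta\le D^{-3}$. By Lemma 2.2, a $\delta$-return can be written
$$\theta=\alpha+\epsilon(\theta),$$
where $\alpha\in\mathbb T$ has order at most $D$ and $\epsilon(\theta)\in\mathbb R$ satisfies $|\epsilon(\theta)|\le\delta/4$. This expression is unique, because distinct such $\alpha$ are at least $D^{-2}$ apart.

If $\theta$, $\theta'$ and $\theta+\theta'$ are all $D^{-3}$-returns, then
$$\epsilon(\theta+\theta')=\epsilon(\theta)+\epsilon(\theta').\tag3$$
Indeed, the difference is rational, with denominator at most $D^3$ and absolute value at most $\frac34D^{-3}$.

**Step 2: a cocycle.** Put $\rho=1/(4D^3)$. Choose a lift $\hat y\in\Sigma$ of every $y\in Y$. For every pair $(y_0,y_1)$, choose $\theta_{01}\in\mathbb T$ with $d(\hat y_0,\theta_{01}\hat y_1)=d(y_0,y_1)$. No continuity is required.

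For a triple of diameter at most $\rho$, the element $h_{012}=\theta_{01}+\theta_{12}-\theta_{02}$ is a $3\rho$-return. Set $\kappa(y_0,y_1,y_2)=\epsilon(h_{012})$. For a quadruple of diameter at most $\rho$, the element
$$h_{123}+h_{013}=h_{012}+h_{023}=\theta_{01}+\theta_{12}+\theta_{23}-\theta_{03}$$
is a $4\rho$-return. By (3), $\kappa$ satisfies the cocycle identity on all such quadruples. It therefore defines an Alexander–Spanier class in $H^2(Y;\mathbb R)$.

We claim that $Q[\kappa]=\pm c_1(\mathcal O(Q))$. For $f\in R_Q$, let $\phi_f=(2\pi)^{-1}\arg f$ on the part of $\Sigma$ where $f\ne0$. For pairs near the diagonal in $\{f\neq0\}$, let $\eta_f(y_0,y_1)$ be the small real lift of
$$\phi_f(\theta_{01}\hat y_1)-\phi_f(\hat y_0)=Q\theta_{01}+\phi_f(\hat y_1)-\phi_f(\hat y_0).$$
The coboundary of $\eta_f$ is congruent to $Q\kappa$ modulo $\mathbb Z$. Near the diagonal both are small, so they are equal. Also, $\eta_f-\eta_{f'}$ is the coboundary of a local branch of $(2\pi)^{-1}\arg(f/f')$. In the Čech–Alexander–Spanier double complex, these two identities identify $Q[\kappa]$, up to sign, with the Chern class of the transition functions $f/f'$.

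**Step 3: width.** Suppose $UW_{2l-1}(Y)<\rho$. Then $Y$ has a finite open cover by sets of diameter less than $\rho$ whose nerve has dimension at most $2l-1$.

The cocycle $\kappa$ is defined on the Vietoris complex of this cover, whose simplices are the finite subsets of its members. This complex has the cohomology of the nerve [Dow]. Hence $[\kappa]^l=0$, contradicting the ampleness of $\mathcal O(Q)$. So $UW_{2l-1}(Y)\ge\rho$.

**Step 4: content.** We use the standard Kähler structure of the quotient [Sj, §2], [HHL]. The orbit types divide $\operatorname{Proj}R$ into finitely many smooth, locally closed subvarieties. Each carries the Riemannian quotient of the metric on its preimage in $\mu^{-1}(0)\cap\{|w|=1\}$. This metric is Kähler, with form $\omega$, and its length distance dominates $d$. The continuous metric $\|f\|([w])=|f(w)|$ on $\mathcal O(Q)$ has Chern form $Q\omega/\pi$ on each stratum.

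Write $Y$ as the union of a smooth Zariski-open subset $Y^\circ$ and finitely many smooth pieces of lower dimension, each contained in one stratum. The latter pieces have zero $2l$-dimensional content.

Pull the metric on $\mathcal O(Q)$ back to a resolution of $Y$. Its local potentials are continuous and are plurisubharmonic on a dense Zariski-open set, hence everywhere. By Bedford–Taylor theory [BT], its total Monge–Ampère mass is $Q^l\deg Y$. Thus
$$\operatorname{Vol}(Y^\circ)\le\frac{\pi^l}{l!}\deg Y.$$
Since $\pi^l/l!$ is the volume of the unit ball in $\mathbb R^{2l}$, we get $HC_{2l}(Y)\le\deg Y$. Now (2) gives $\rho\le16l(\deg Y)^{1/2l}$. ∎

We need the following consequence, with a threshold independent of the subvariety.

**Proposition 3.2.** *There is $a_0=a_0(G,V)$ with the following property. Let $a\ge a_0$, let $Z\subset X$ be an irreducible subvariety of dimension $k\ge1$, and let $z$ be a smooth point of $Z$. Then some $h\in R_{\le a}$ has a nonzero restriction to $Z$ that vanishes at $z$ to order at least $a/(2^{13}k^2D^6)$.*

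*Proof.* Let $\mathbb C[Z]_{\le a}$ be the image of $R_{\le a}$. Pass to the ideal of top-degree forms of $I_Z$, and then to a minimal prime of dimension $k$. This gives a graded quotient domain $B$ of $R$, of dimension $k$, with $\dim\mathbb C[Z]_{\le a}\ge\dim B_{\le a}$. Put $Y=\operatorname{Proj}B$ and $l=k-1$.

By Proposition 3.1, the degree of $Y$ in the embedding given by $R_Q$ is at least
$$\delta=\lceil Q^l(64kD^3)^{-2l}\rceil.$$
This also holds for $l=0$. Projecting $Y$ birationally onto a hypersurface gives
$$\dim B_{Qi}\ge\delta\binom{i-\delta+l}{l}\qquad(i\ge\delta).$$

Let $q$ be the greatest common divisor of the degrees occurring in $B$. It divides $Q$. The element $1/q\in\mathbb T$ fixes the points of $\Sigma$ over $Y$, so $q\le D$ by Lemma 2.2.

The semigroup of degrees of $B$ is generated by some of the degrees of a fixed generating set of $R$. Hence each of the $Q/q$ residue classes modulo $Q$ that occur contains the degree of a nonzero element, bounded independently of $Z$. Multiplying by these elements and summing, we get, uniformly in $Z$ as $a\to\infty$,
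$$\dim B_{\le a}\ge(1-o(1))\,D^{-1}(64kD^3)^{-2l}\,\frac{a^k}{k!}\ge\frac1{k!}\Bigl(\frac a{2^{12}k^2D^6}\Bigr)^k.$$
Vanishing to order $L$ at $z$ imposes at most $\binom{L+k-1}k$ conditions. The assertion follows. ∎

## 4. A log canonical centre in a prescribed fibre

In this section assume $R\ne\mathbb C$ and $N\le2(g+1)\Delta$. Fix a closed orbit $O=Gv$. It is the image of $G\to\operatorname{End}V$ under a linear map, so $\deg O\le\Delta$.

A *valuation* will mean a quasi-monomial valuation with a centre on $V$. The trivial valuation is allowed, and centres are closed subvarieties. Write $A(\nu)$ for the log discrepancy. Let $\mathcal V$ be the set of valuations whose centre contains $v$. A formal product $\mathfrak c$ of ideals with nonnegative real exponents is *log canonical* (lc) at $v$ if $\nu(\mathfrak c)\le A(\nu)$ for all $\nu\in\mathcal V$.

We use three standard results.

* Log canonical thresholds are lower semicontinuous in families, also when the point moves [DK].
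* Retracting a valuation to a monomial valuation on a log resolution of given ideals preserves its values on those ideals. It does not increase $A$, and can only enlarge the centre [JoM].
* Multiplier ideals satisfy the summation formula [Tak], [JM, Corollary 2]:
$$\mathcal J\bigl((\textstyle\sum_i\mathfrak b_i)^\lambda\bigr)=\displaystyle\sum_{\sum\lambda_i=\lambda}\mathcal J\bigl(\textstyle\prod_i\mathfrak b_i^{\lambda_i}\bigr).$$

The next lemma is in the spirit of the convexity theorem of Xu and Zhuang [XZ].

**Lemma 4.1.** *Let $\mathfrak a_i$ be finitely many nonzero ideals, and let $\nu,\nu'\in\mathcal V$. Take rational numbers $0\le u_i\le\nu(\mathfrak a_i)+\nu'(\mathfrak a_i)$ and $a>A(\nu)+A(\nu')$. Then some $\nu''\in\mathcal V$ satisfies $A(\nu'')\le a$ and $\nu''(\mathfrak a_i)\ge u_i$ for all $i$.*

*Proof.* Discard the indices with $u_i=0$. If none remain, use the trivial valuation. Otherwise choose $\ell>0$ with every $\ell/u_i$ integral, and put $\mathfrak b_i=\mathfrak a_i^{\ell/u_i}$ and $\mathfrak b=\sum\mathfrak b_i$.

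If $\sum\lambda_i=a/\ell$, then the values of $\nu$ and $\nu'$ on $\prod\mathfrak b_i^{\lambda_i}$ add up to at least $a$. So this product is not lc at $v$. By the summation formula, $\mathcal J(\mathfrak b^{a/\ell})$ is nontrivial at $v$. Hence some divisorial $\nu''\in\mathcal V$ has $A(\nu'')\le(a/\ell)\nu''(\mathfrak b)$. Scale it so that $\nu''(\mathfrak b)=\ell$. ∎

Choose a positive integer $J=O(\Lambda)$ such that, with $\tau=2^{15}J^3D^6$,
$$J>3+\log N+\log\Delta+g\log(N+J\tau).\tag4$$
This is possible because, for $J=\lceil C_1\Lambda\rceil$ with $C_1\ge2$, the right side is $O(\Lambda\log C_1)$.

**Proposition 4.2.** *There are integers $m\ge1$ and $t$ with $N<t\le N+J\tau$, nonzero $G$-submodules $U_i\subset S_{\le tm}$, numbers $p_i>0$ with sum $1$, and $\nu\in\mathcal V$ with centre $W$, such that:*

1. *the product $\mathfrak c=\prod_i(U_iS)^{p_i/m}$ is lc at $v$, and $\nu(\mathfrak c)=A(\nu)$;*
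2. *$\dim W<J$ and $\Pi(W)=\{\Pi(v)\}$.*

*Proof.* Fix a large integer $m$, and consider integers $t\in[N,N+J\tau]$. A *frame* $\mathcal U=(U_i)$ is a decomposition of $S_{\le tm}$ into irreducible $G$-submodules. Write $\nu(U_i)=\nu(U_iS)$, and put
$$\Theta(\nu,\mathcal U)=m^{-N}\sum_i(\dim U_i)\,e^{-\nu(U_i)/m},$$
$$F(t)=\inf_{\nu\in\mathcal V,\ \mathcal U}\bigl(A(\nu)+\log\Theta(\nu,\mathcal U)\bigr).$$

For fixed $\nu$, filter $S_{\le tm}$ by the submodules $\{f:\nu(\gamma f)\ge b\text{ for all }\gamma\in G\}$. Every frame adapted to this filtration minimizes $\Theta(\nu,\cdot)$. Indeed, for each $b$ it maximizes the total dimension of the $U_i$ with $\nu(U_i)\ge b$.

**Step 1: the infimum is attained.** For a fixed frame, it suffices to consider monomial valuations on a log resolution of the ideals $U_iS$. Those in $\mathcal V$ form finitely many closed simplicial cones. Some $U_i$ does not vanish at $v$, so $\Theta\ge m^{-N}$. The functional is therefore continuous and tends to infinity on each cone, and it attains its minimum.

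This minimum depends only on the dimensions of the $U_i$, the multiplicities and discrepancies on the resolution, and which strata meet the fibre over $v$. All frames lie in a finite union of products of Grassmannians. By resolution over generic points and Noetherian induction, finitely many such sets of data suffice for all frames. So $F(t)$ is attained.

**Step 2: every minimizer satisfies assertion 1.** Let $(\nu,\mathcal U)$ be a minimizer. Take $p_i$ proportional to $(\dim U_i)e^{-\nu(U_i)/m}$, with sum $1$. For $\nu'\in\mathcal V$ and $\varepsilon\ge0$, Lemma 4.1 and a passage to the limit give
$$F(t)\le A(\nu)+\varepsilon A(\nu')+\log\Bigl(m^{-N}\sum_i(\dim U_i)\,e^{-(\nu(U_i)+\varepsilon\nu'(U_i))/m}\Bigr).$$
Equality holds at $\varepsilon=0$. Differentiating there gives $A(\nu')\ge\nu'(\mathfrak c)$. Differentiating along $(1+\varepsilon)\nu$, where both signs of $\varepsilon$ are allowed, gives $A(\nu)=\nu(\mathfrak c)$.

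**Step 3: an upper bound.** Let $\nu$ be the order of vanishing along the component of $O$ through $v$. Then $A(\nu)=n_0:=\operatorname{codim}O\ge1$. The associated filtration is given by the powers of $I_O$.

Choose $n_0$ constant directions that are generically transversal to every component of $O$. Taking derivatives of order $b$ in these directions embeds the $b$th graded piece in a sum of $\binom{b+n_0-1}{n_0-1}$ copies of $\mathbb C[O]_{\le tm}$. For an adapted frame we get
$$\Theta\le m^{-N}(1-e^{-1/m})^{-n_0}\dim\mathbb C[O]_{\le tm}.$$
As $m\to\infty$, the right side tends to $\deg O\cdot t^{\dim O}/(\dim O)!$. So, for large $m$,
$$F(t)\le N+1+\log\Delta+g\log t.\tag5$$

**Step 4: a lower bound.** Suppose the centre of $\nu$ has dimension at least $j$. We claim that every frame satisfies
$$A(\nu)+\log\Theta(\nu,\mathcal U)\ge N-2-\log N+j\log\Bigl(1+\frac{t-N}j\Bigr),\tag6$$
where the last term is $0$ for $j=0$.

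Choose linear coordinates $x_1,\dots,x_{N-j},y_1,\dots,y_j$ with the $y_i$ algebraically independent on the centre. Use the lexicographic order with the $x_i$ first. If $f$ has leading monomial $x^\alpha y^{\alpha'}$, then
$$\nu(f)\le A(\nu)\max_i\alpha_i,\tag7$$
where an empty maximum is $0$.

To prove (7), let $a(y)x^\alpha$ be the leading term of $f$ as a polynomial in $x$. Choose a point $P$ of the centre with $a(P)\ne0$. Translate $x$ so that it vanishes at $P$; this preserves the leading term. A one-parameter scaling of $x$ fixes $P$ and degenerates $f$ to $a(y)x^\alpha$. Semicontinuity gives $\operatorname{lct}_P(f)\ge1/\max\alpha_i$, which implies (7).

Take a basis $(f_{\alpha,\alpha'})$ of $S_{\le tm}$ adapted both to the values of $\nu$ and to the flag of leading monomials. It minimizes $\sum e^{-\nu(f)/m}$ among all bases. Hence
$$m^N\Theta(\nu,\mathcal U)\ge\sum e^{-\nu(f_{\alpha,\alpha'})/m}.$$
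Restrict the sum to
$$\Gamma=\{(\alpha,\alpha'):|\alpha|\le(N-j)m,\ |\alpha'|\le(t-N+j)m\}.$$
By symmetry, each $\alpha_i$ has mean at most $m$ on $\Gamma$. Applying (7) to the product of the corresponding basis elements shows that their mean valuation is at most $mA(\nu)$. Jensen's inequality now gives
$$e^{A(\nu)}\Theta\ge\frac{|\Gamma|}{m^N}\ge\frac{(N-j)^{N-j}}{(N-j)!}\cdot\frac{(t-N+j)^j}{j!}.$$
Since $n^n/n!\ge e^{n-1}/\sqrt N$ for $0\le n\le N$, this proves (6).

**Step 5: choosing $t$.** By (4), (5) and (6), the numbers $F(N+i\tau)$, $0\le i\le J$, lie in an interval of length less than $J$. Hence some $t=N+i\tau$ with $i\ge1$ satisfies
$$F(t)-F(t-\tau)<1.\tag8$$
Fix this $t$ and a minimizing valuation $\nu$, with centre $W$ of dimension $j$. Then $j<J$. Otherwise (6), applied with $J$ in place of $j$, would contradict (4) and (5), because $t-N\ge2J$.

**Step 6: the centre lies in one fibre.** Suppose $Z=\overline{\Pi(W)}$ has positive dimension. Choose a subspace $E\subset R_{\le\tau m}$ that maps isomorphically onto $\mathbb C[Z]_{\le\tau m}$. Choose general points $w_n\in W$ converging to $v$, and put $L=4Jm$.

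Since $\dim Z<J$ and $m$ is large, Proposition 3.2 gives elements $h_n\in E$, of norm $1$ in some fixed norm, with
$$h_n\in\mathfrak m_{w_n}^L+I_W.$$
Pass to a subsequence converging to $h\in E$. Then $h\ne0$, so $h$ is nonzero on $W$ and $\nu(h)=0$.

By semisimplicity, there is a frame $\mathcal U$ adapted both to the filtration of $\nu$ and to the submodule $hS_{\le(t-\tau)m}$. The pair $(\nu,\mathcal U)$ is a minimizer. The members of $\mathcal U$ inside this submodule are the $hU_i'$, for a frame $\mathcal U'$ of $S_{\le(t-\tau)m}$. By (8), their total weight is
$$p=\frac{\Theta(\nu,\mathcal U')}{\Theta(\nu,\mathcal U)}\ge e^{F(t-\tau)-F(t)}>\frac1e.$$
Thus the product from Step 2 factors as $\mathfrak c=h^{p/m}\mathfrak c_0$, where $\mathfrak c_0$ is a product of ideals with nonnegative exponents. The product $\mathfrak c$ is lc at $v$, and $\nu(\mathfrak c_0)=A(\nu)$.

Realize $\nu$ as a monomial valuation in coordinates defining a stratum $\Xi$ of a log resolution. As $w_n$ is general, $W$ is smooth there, and there is a point of the open stratum over $w_n$ at which $\Xi\to W$ is smooth. At this point, adjoin $j$ further coordinates pulled back from functions that restrict to local parameters of $W$ at $w_n$. Give them weight $\varepsilon>0$, where $\varepsilon L\le\nu(I_W)$ and $\varepsilon$ is independent of $n$.

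The resulting monomial valuation $\nu_n$ is centred at $w_n$ and satisfies
$$\nu_n\ge\nu\ \text{ on }S,\qquad A(\nu_n)=A(\nu)+j\varepsilon,\qquad\nu_n(h_n)\ge\varepsilon L.$$
Since $pL/m>J$, it follows that
$$\operatorname{lct}_{w_n}(h_n^{p/m}\mathfrak c_0)\le\frac{A(\nu)+j\varepsilon}{A(\nu)+J\varepsilon}<1.$$
This bound is independent of $n$. Semicontinuity gives $\operatorname{lct}_v(\mathfrak c)<1$, a contradiction. So $Z$ is the point $\Pi(v)$. ∎

## 5. Construction of the invariants

Keep the assumptions of §4 and the data of Proposition 4.2. Put
$$W^*=\overline{GW},\qquad k_0=t-N+J,\qquad s=J+g.$$
Then $O\subset W^*\subset\Pi^{-1}(\Pi(v))\ne V$ and $\dim W^*<s$.

**Proposition 5.1.** *Let $U'\subset S_{\le d}$ be a subspace with $|U'|\ge c\langle w\rangle^{-a}$ on $W^*$, where $a,d\in\mathbb N$. Then there is a polynomial $f$ with*
$$\deg f\le k_0D_0+2+s(d+a)$$
*that equals $1$ on $O$ and $0$ on the common zero set of $U'$.*

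*Proof.* Put $\varphi=\sum_i(p_i/m)\log|U_i|^2$.

**Step 1: integrability at infinity.** View the $U_i$ as spaces of sections of $\mathcal O(tm)$ on $\mathbb P^N\supset V$. This extends $\mathfrak c$ to $\mathbb P^N$. The $G$-stable multiplier ideal $\mathcal J_0=\mathcal J(\mathbb P^N,\mathfrak c^{1-\varepsilon})$ is independent of $\varepsilon$ for small $\varepsilon>0$, and it is trivial at $v$.

Let $\mathcal I$ be the ideal of the closure $\overline W\subset\mathbb P^N$. Take $0<\varepsilon\ll\eta\ll1$, and put $\mathcal J_1=\mathcal J(\mathfrak c^{1-\varepsilon}\mathcal I^\eta)$. The valuation $\nu$ shows that $\mathcal J_1$ is nontrivial at $v$.

By Nadel vanishing [Laz, §9.4], neither $\mathcal J_0(k)$ nor $\mathcal J_1(k)$ has higher cohomology for $k\ge t-N$. The same then holds for $(\mathcal J_0/\mathcal J_1)(k)$. This quotient is supported on $\overline W$, which has dimension less than $J$. By Castelnuovo–Mumford regularity, $(\mathcal J_0/\mathcal J_1)(k_0)$ is globally generated. Its sections lift to the $G$-module
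$$U=H^0(\mathcal J_0(k_0))\subset S_{\le k_0}.$$

The stalk of the quotient at $v$ is a nonzero quotient of $\mathcal O_v$, so $|U|(v)\ne0$. Lemma 2.3 gives
$$|U|\ge c\langle w\rangle^{-k_0(D_0-1)}\quad\text{on }W^*.\tag9$$
The analytic description of $\mathcal J_0$ gives, for every small $\varepsilon>0$,
$$\int_V|U|^2e^{-(1-\varepsilon)\varphi}\langle w\rangle^{-2(J+2)}<\infty.\tag{10}$$
Here we integrate against Lebesgue measure and use $k_0+N+1-(1-\varepsilon)t\le J+2$.

**Step 2: a cutoff.** The closed cone over the image of $W^*$ in $(U')^*$ has dimension at most $s$. So $s$ general linear forms vanish together on this cone only at the origin. Hence a general tuple $b=(b_1,\dots,b_s)$ in $U'$ satisfies
$$|b|\ge c\langle w\rangle^{-a}\quad\text{on }W^*.\tag{11}$$

Consider the set where the left side of (9) or (11) is at most half the right side. It is closed, semialgebraic and disjoint from $W^*$. If the tuple $q$ generates $I_{W^*}$, then $1/|q|$ has polynomial growth on this set [BCR, Proposition 2.6.2]. Multiply the entries of $q$ by a large constant and by all monomials up to a large degree. After this change, (9) and (11) hold on $\{|q|\le1\}$, with smaller constants.

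Let $\chi$ be a smooth function of $|q|^2$ that equals $1$ for $|q|\le\frac12$ and $0$ for $|q|\ge1$. Put $\Omega=\{\frac12\le|q|\le1\}$. For some constant $C'$,
$$i\partial\chi\wedge\bar\partial\chi\le C'\,\mathbf 1_\Omega\; i\partial\bar\partial\log(1+|q|^2).$$

**Step 3: solving $\bar\partial$.** Put $M=J+2+k_0(D_0-1)+sa$. Choose a new $\eta>0$ with $2\eta\deg q\le1$, and then $\varepsilon\ll\eta$. Define the plurisubharmonic weight
$$\psi=(1-\varepsilon)\varphi+s\log|b|^2+\eta\log|q|^2+\eta\log(1+|q|^2)+M\log\langle w\rangle^2.$$
By (9), (10) and (11), we have $\int_\Omega e^{-\psi}<\infty$. The Hörmander–Demailly estimate for semipositive weights [Dem] gives a function $u$ with
$$\bar\partial u=\bar\partial\chi,\qquad\int_V|u|^2e^{-\psi}\le\frac{C'}\eta\int_\Omega e^{-\psi}<\infty.$$

The function $f=\chi-u$ is entire, and $u$ is holomorphic near $O$ and near $\{b=0\}$. The weight $e^{-\psi}$ is not integrable at any point of $\{b=0\}$, since $b$ has $s$ entries. Nor is it integrable at any point of $O$: the ideal $\mathcal J(\mathfrak c^{1-\varepsilon}I_{W^*}^\eta)$ is $G$-stable, and $\nu$ shows that it is nontrivial at $v$. Hence $u$ vanishes on both sets, and $f$ takes the required values.

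Finally, $e^\psi$ is bounded by a constant times $\langle w\rangle^{2M'}$, where $M'=t+sd+1+M>N$. So $\int|f|^2\langle w\rangle^{-2M'}<\infty$. Therefore $f$ is a polynomial of degree at most
$$M'-N-1=k_0D_0+2+s(d+a).\qquad∎$$

### Proof of Theorem 1

The lower bound is Lemma 2.1. For the upper bounds, let $O=Gv$ and $O'=Gv'$ be distinct closed orbits.

Replace $V$ by the linear span of $O\cup O'$. This does not increase $D$, $D_0$ or $\Delta$, and invariants extend to the original space by an equivariant projection. An irreducible affine variety of degree $\delta$ and dimension at most $g$ spans a linear space of dimension at most $\delta+g$. So we now have $N\le2(g+1)\Delta$, and Proposition 5.1 applies to either orbit. Put
$$k_1=(J\tau+J)D_0+2+s=O(\Lambda^4D^6D_0).$$

First apply Proposition 5.1 to $O$, taking for $U'$ the affine functions that vanish at $v'$. Here $d=1$ and $a=0$, because $v'\notin W^*$. We get $f$ of degree at most $k_1$ with $f|_O=1$ and $f(v')=0$.

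If $v'=0$, averaging $f$ over $K$ gives an invariant without constant term that is nonzero on $O$. This proves the bound on $\sigma$.

In general, exchange the roles of the two orbits in this construction. The polynomial $1-f$ then shows that the $G$-module $U'=I_{O'}\cap S_{\le k_1}$ does not vanish at $v$. By Lemma 2.3, we may apply Proposition 5.1 to $O$ and this $U'$, with $d=k_1$ and $a=k_1(D_0-1)$. We get a polynomial equal to $1$ on $O$ and $0$ on $O'$, of degree at most
$$k_1+sk_1D_0=O(\Lambda^5D^6D_0^2).$$
Averaging over $K$ proves the bound on $\beta_{\rm sep}$. The bound on $\beta$ follows from (1). ∎

## 6. Proofs of the corollaries

*Proof of Corollary 2.* By Weyl's polarization theorem, $\beta(G,V^{\oplus k})\le\beta(G,V^{\oplus\dim V})$. This gives the uniformity in $k$. It remains to estimate $D$ and $\Delta$.

**Part 1.** Let $M$ be the $3n\times n^3$ incidence matrix of slices and tensor entries. A monomial $x^\alpha$ is $T$-invariant exactly when $M\alpha=\lambda\mathbf 1$ for some $\lambda$, and then $|\alpha|=n\lambda$. Circuits correspond to vertices of $\{p\ge0:Mp=\mathbf 1\}$. By Cramer's rule and Hadamard's inequality, each vertex has a common denominator at most $3^{3n/2}$. Hence $D\le n3^{3n/2}$. Bézout's theorem gives $\Delta\le n^33^{3n^2}$, so $\Lambda=O(n^4)$.

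**Part 2.** Let the columns of $M$ be the exponent vectors of the monomials of degree $d$. Now $d|\alpha|=n\lambda$, and the same argument gives $D\le nd^{n-1}$ and $\Delta\le nd^{n^2}$. The space of forms has dimension at most $(d+1)^n$. This proves the upper bound.

For the lower bound, use the monomials $z_i^{d-1}z_{i+1}$ for $i<n$, together with $z_n^d$. On these columns, $Mp=\mathbf 1$ has the unique solution
$$p_1=\frac1{d-1},\qquad p_i=\frac{1-p_{i-1}}{d-1}\quad(1<i<n),\qquad p_n=\frac{1-p_{n-1}}d.$$
It is positive, and $p_{n-1}$ has reduced denominator $(d-1)^{n-1}$. For the corresponding circuit $\alpha=\lambda p$, this denominator divides $\lambda$. It is coprime to $d$, so it divides $|\alpha|$. Now apply Lemma 2.1.

**Part 3.** Cramer's rule gives $D=O_G(d^r)$. The monoid of dominant weights is finitely generated, so the matrix coefficients of $V$ have degree $O_G(d)$ in fixed generators of $\mathbb C[G]$. Hence $\Delta=O_G(d^g)$ and $\Lambda=O_G(\log d)$.

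**Part 4.** An eigenvalue of order $q$ has degree at most $n$ over $\mathbb Q$, so $q\le2n^2$. Minkowski's reduction modulo $3$ gives $|G|\le3^{n^2}$. ∎

*Proof of Corollary 3.* The upper bound is Theorem 1 with $g=0$, $D_0=1$, $D\le o(G)$ and $\Delta\le|G|$.

For the lower bound, put $b=\beta_{\rm sep}(G)$. The separating Noether number does not increase on passing to a subgroup [KK, Theorem B]. Cyclic subgroups give $b\ge o(G)\ge2$.

We also have $\beta_{\rm sep}(C_p^k)>k$ for $p$ prime. To see this, use $k$ independent characters and the inverse of their product. Every invariant monomial of degree at most $k$ is then a $p$th power. It cannot separate the distinct orbits of $(1,\dots,1,1)$ and $(1,\dots,1,e^{2\pi i/p})$.

So every abelian subgroup of $G$ has rank and exponent at most $b$, and hence order at most $b^b$. By Pyber's theorem [Pyb], some abelian subgroup has order at least $\exp(c\sqrt{\log|G|})$, with $c>0$ absolute. Thus $\log|G|\le b^{O(1)}$, which proves the lower bound.

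The examples follow from Landau's estimate $\log o(S_n)\sim\sqrt{n\log n}$ and from $o(\mathrm{GL}_n(\mathbb F_q))=q^n-1$. ∎
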